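\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{condi}{Condition}
\newtheorem{exmp}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Dimension-Free Simes Inference for Correlated $t$-Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Simes test for arbitrarily correlated $t$-statistics, each studentized by its own variance estimate. We prove that its size at nominal level $\alpha$ is at most $C\alpha$, where $C$ does not depend on the number of tests, the degrees of freedom, or the covariance matrix. This settles a question of Wei \cite{Wei}. It also yields a uniform bound of order $\alpha\log(1/\alpha)$ on the false discovery rate (FDR) of the Benjamini--Hochberg procedure. Our main technical result is a weak type $(1,1)$ inequality for the maximal function over spherical caps, with a constant independent of the dimension. The proof averages e-values at each threshold and uses their approximate convexity to decouple the thresholds along a branching Brownian motion.
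\end{abstract}

\textit{Running title}: Simes inference for $t$-tests

\textit{Key words}: Simes test; Studentization; FDR control; E-values; Maximal inequality; Spherical caps; Branching Brownian motion

\section{Introduction}

Testing thousands of correlated features from a modest number of samples is a routine task in genomics and neuroimaging. A typical analysis computes one $t$-statistic per feature and passes the p-values to the Simes test \cite{Simes} or the Benjamini--Hochberg (BH) procedure \cite{BH}. The classical guarantees for these methods require independence or positive dependence \cite{Sarkar,BY}, and neither can be checked when the features far outnumber the samples. Under arbitrary dependence, the error rate can exceed its nominal level by a factor of order $\log m$, where $m$ is the number of tests \cite{Hommel,BY}.

For Gaussian statistics with known variances, Wei \cite{Wei} recently removed this factor: the two-sided Simes test has size at most $e\alpha$ under every correlation matrix. In practice the variances have to be estimated. Section 7 of the revised version of \cite{Wei} leaves open whether a bound $C\alpha$ then holds for all degrees of freedom $\nu$, all numbers of tests, and all covariance matrices.

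Studentization changes the geometry. The acceptance region of a $z$-test is a slab, and the Gaussian proof depends on its convexity and symmetry. A $t$-statistic is a function of an angle, and its rejection regions are spherical caps. The Simes statistic is therefore governed by a Hardy--Littlewood maximal function on the $\nu$-dimensional sphere, for which covering arguments give constants that grow with $\nu$.

We show that an absolute constant exists. Section \ref{sec2} states this result, its consequence for the FDR, and the underlying inequality for caps. Section \ref{sec3} presents the main tool, a maximal inequality for approximately convex functions of a Gaussian vector. All proofs are in Appendices \ref{appA}--\ref{appB}. Our constant is not optimized, and we do not decide whether the value $C=e$ proposed in \cite{Wei} is admissible.

\subsection{Related work}

For known variances, Zhang \cite{Zhang} proved the exact two-sided Simes inequality in several regimes, while Dobriban \cite{Dob} and Lei \cite{Lei} showed that BH can exceed its nominal FDR. Su \cite{Su} showed how a Simes bound for the true nulls yields an FDR bound. We use Su's argument, as well as Wei's idea of replacing exceedance counts by convex scores.

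For caps on the $d$-sphere, Knopf \cite{Knopf} obtained the weak type constant $O(d^{3/2})$ and Li \cite{Li} obtained $O(d)$. For balls in $\R^d$, Stein and Str\"omberg \cite{SS} obtained $O(d)$ and asked about a dimension-free bound. Spector and Stockdale \cite{SpSt} recently obtained $O(\sqrt d\log d)$.

Our proof borrows several devices. We use the localization theorem of Naor and Tao \cite{NT} and Stein's amplification by random rotations \cite{Stein}. The relation between hitting probabilities and energies on trees is due to Lyons \cite{Lyons}, and the spine construction follows \cite{LPP}. The quantity $\mathcal E$ below comes from parabolic capacity theory \cite{Pierre}. Eldan and Lee \cite{EL} and Lehec \cite{Lehec} perturbed a F\"ollmer drift in its own direction to prove anti-concentration for a single function. Here such a perturbation is used to bound the occupation times of a spine.

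\subsection{Notation}

Let $\sigma_d$ be the uniform probability on the unit sphere $S^d\subset\R^{d+1}$, and let $B(x,\theta)$ be the closed cap with center $x$ and geodesic radius $\theta$. Let $\gamma$ be the standard Gaussian measure on $\R^n$, and write $\dv_\gamma Y=\dv Y-x\cdot Y$. We set $\psi(u)=u/(1+u)$ for $u\ge0$. The letters $c,C,C_0,C_1,\dots$ denote positive absolute constants, and $c,C$ may change from line to line.

\section{Simes inference for correlated $t$-tests}\label{sec2}

\subsection{A brief review of the Simes and BH procedures}

Let $P_1,\dots,P_m$ be p-values with order statistics $P_{(1)}\le\dots\le P_{(m)}$. Let $\mathcal H_0$ index the true nulls, and put $\pi_0=\#\mathcal H_0/m$. For $0<\alpha<1$, let $\widehat k$ be the largest $k$ with $P_{(k)}\le\alpha k/m$, or zero if there is none. The Simes test rejects the global null if $\widehat k\ge1$. The BH procedure rejects the hypotheses with the $\widehat k$ smallest p-values. Its false discovery proportion (FDP) is the number of rejected true nulls divided by $\widehat k\vee1$, and $\mathrm{FDR}=\E(\mathrm{FDP})$.

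\subsection{Size and FDR control}

\begin{condi}\label{c1}
For some integer $\nu\ge1$, there are random points $v_j\in S^\nu$, $j\in\mathcal H_0$, and a point $\Xi\sim\sigma_\nu$ independent of them, such that for each $j\in\mathcal H_0$,
\[
P_j\ge \bar F_\nu(|T_j|),\qquad T_j=\sqrt\nu\cot\angle(\Xi,v_j).
\]
Here $\bar F_\nu$ is the survival function of Student's $t_\nu$ distribution.
\end{condi}

The joint law of the $v_j$ is unrestricted, and so are the non-null p-values. Section \ref{sec23} shows that Condition \ref{c1} covers the usual one-sided and two-sided $t$-tests.

\begin{theorem}\label{t1}
There is an absolute constant $C$ such that under Condition \ref{c1}, for all deterministic weights $w_j\ge0$ and all $y>0$,
\[
\PP\Big(\sup_{0<t\le1}\frac1t\sum_{j\in\mathcal H_0}w_j\one\{P_j\le t\}\ge y\Big)\le\frac Cy\sum_{j\in\mathcal H_0}w_j .
\]
In particular, under the global null the Simes test rejects with probability at most $C\alpha$.
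\end{theorem}

\begin{corollary}\label{cor1}
Assume Condition \ref{c1} and $\pi_0>0$, and put $u=\min(1,C\pi_0\alpha)$. Then BH satisfies $\PP(\mathrm{FDP}\ge x)\le u/x$ for $0<x\le1$, and $\mathrm{FDR}\le u\log(e/u)$.
\end{corollary}

When the non-null p-values are unrestricted, the order $\alpha\log(1/\alpha)$ cannot be improved even for independent nulls \cite{Su}. Theorem \ref{t1} rests on the following geometric statement.

\begin{theorem}\label{t2}
There is an absolute constant $C$ such that for every $d\ge1$, every finite positive measure $\mu$ on $S^d$, and every $y>0$,
\[
\sigma_d\Big\{x:\ \sup_{\theta>0}\frac{\mu(B(x,\theta))}{\sigma_d(B(x,\theta))}\ge y\Big\}\le\frac{C\mu(S^d)}y .
\]
\end{theorem}

Rescaling near a point recovers the same inequality for Euclidean balls. The testing problem needs the whole range of radii, including caps close to a hemisphere.

\subsection{Models satisfying Condition \ref{c1}}\label{sec23}

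\begin{exmp}[Multivariate linear model]
Let $y_j=X\beta_j+\varepsilon_j\in\R^N$ for $1\le j\le m$, where the fixed design $X$ has full column rank $N-\nu$. The rows of $(\varepsilon_1,\dots,\varepsilon_m)$ are i.i.d.\ $\mathcal N(0,\Sigma)$, where $\Sigma$ is any covariance matrix with positive diagonal. The first coordinate of each $\beta_j$ is tested by its own one-sided or two-sided $t$-test.
\end{exmp}

To verify Condition \ref{c1}, project the errors and the first column of $X$ onto the orthogonal complement of the other columns, and normalize. This gives points $v_j'$ and a fixed point $\Xi'$ in $S^\nu$. The joint law of the $v_j'$ is invariant under a common rotation. Hence, for an independent Haar rotation $O$, the point $\Xi=O\Xi'$ is uniform and independent of the points $v_j=Ov_j'$. The variable $T_j$ is the $t$-statistic computed from $\varepsilon_j$. This example includes one-sample and pooled two-sample tests.

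\begin{exmp}[Correlation screening]
A response vector with $\nu+2$ i.i.d.\ Gaussian entries is independent of the collection of null feature vectors, which are nonconstant and otherwise arbitrary. Each feature is tested by Pearson's correlation test.
\end{exmp}

Here $\Xi$ and the $v_j$ are the centered and normalized response and features.

\section{A maximal inequality in Gaussian space}\label{sec3}

\subsection{Approximate convexity and energy}

Let $\mathcal T$ be a finite subset of $[t_0,t_1]\subset(0,\infty)$, and let $A_t:\R^n\to[0,\infty)$ be continuous for $t\in\mathcal T$. We call a function $A\ge0$ \emph{$\Lambda$-convex} if
\[
A(x+\zeta)+A(x-\zeta)\ge2e^{-\Lambda|\zeta|^2}A(x)\qquad\text{for all }x,\zeta .
\]
A finite maximum of $\Lambda$-convex functions is $\Lambda$-convex.

\begin{condi}\label{c2}
For some $\Lambda>0$, each $A_t$ is $\Lambda/(t\wedge1)$-convex.
\end{condi}

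\begin{condi}\label{c3}
There are functions $\phi\ge0$ and $R$ and a vector field $Y$ on $[t_0,t_1]\times\R^n$, all smooth and bounded with bounded derivatives, such that $\partial_t\phi=\dv_\gamma Y+R$, and $\phi_t\ge1$ on $\{A_t\ge1/4\}$ for each $t\in\mathcal T$.
\end{condi}

\begin{theorem}\label{t3}
Under Conditions \ref{c2}--\ref{c3}, we have $\gamma\{\max_{t\in\mathcal T}A_t\ge1\}\le C_\Lambda\mathcal E$, where $C_\Lambda$ depends only on $\Lambda$ and
\[
\mathcal E=\sup_t\int\phi_t\,d\gamma+\int_{t_0}^{t_1}\!\!\int\big(|\nabla\phi|^2+|Y|^2+|R|\big)\,d\gamma\,dt .
\]
\end{theorem}

In our application, $t$ encodes the p-value threshold. Up to a constant factor, $A_t$ is an average of e-values, one for each test, so its mean is bounded under any dependence. The difficulty is the maximum over thresholds.

\subsection{Outline of the decoupling argument}\label{sec32}

Fix times $0=r_0<\dots<r_{D+1}=r_*\le1$ with $r_{k+1}-r_k\le2^{-k}$. A Brownian particle $\emptyset$ starts at a point $x_0\in\R^n$. At each of the times $r_1,\dots,r_D$, every particle $v$ is replaced by two children $v1,v2$, which then move independently. The particles of generation $D$ are the leaves, and $X_v$ is the position of leaf $v$ at time $r_*$. Let $(B_r)$ be a single Brownian motion started at $x_0$.

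\begin{proposition}\label{p1}
If a continuous $\Lambda$-convex function $A_v$ is attached to each leaf, then
\[
\PP\big(\max_vA_v(B_{r_*})\ge1\big)\le C_\Lambda\,\PP\big(\max_vA_v(X_v)\ge1/4\big).
\]
\end{proposition}

In the \emph{dyadic tree}, $x_0=0$, $r_k=1-2^{-k}$ for $k\le D$, and $r_*=1$. We identify generation $k$ with the intervals $(i2^{-k},(i+1)2^{-k}]\subset(0,1]$, and write $X_t$ for the final position of the leaf containing $t$.

\begin{proposition}\label{p2}
Let $\mathcal T\subset(0,1]$ be finite. Let $\phi\ge0$ be bounded and continuous on $[\min\mathcal T,2]\times\R^n$, with $\nabla\phi,Y\in L^2(dt\,d\gamma)$ and $\sup_t\int\phi_t\,d\gamma\le1/2$. Assume that for all $s<t$ and all bounded Lipschitz $G\ge0$,
\begin{equation}\label{weak}
\int G(\phi_s-\phi_t)\,d\gamma\le\int_s^t\!\!\int|\nabla G|\,|Y_u|\,d\gamma\,du .
\end{equation}
Then in the dyadic tree,
\[
\limsup_{D\to\infty}\PP\big(\max_{t\in\mathcal T}\phi_t(X_t)\ge1\big)\le C\iint(|\nabla\phi|^2+|Y|^2)\,d\gamma\,dt .
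\]
\end{proposition}

Both propositions are proved by following one line of descent. Attach a Borel target set $S_v$ to each leaf. Let $h_v(r,x)$ be the probability that particle $v$, located at $x$ at time $r$, has a descendant leaf that ends in its target. Put $h_0=h_\emptyset(0,x_0)$; we may assume $h_0>0$. For $r<r_*$, each $h_v$ is either identically zero or smooth in $x$ and positive. When $v$ splits,
\[
h_v=h_{v1}+h_{v2}-h_{v1}h_{v2}=(1-\ell_v)(h_{v1}+h_{v2}),
\]
where $\ell_v=\ell(h_{v1},h_{v2})\le1/2$, $\ell(p,q)=pq/(p+q)$, and $\ell(0,0)=0$. The function $\ell$ is nondecreasing in each argument and homogeneous of degree one. We call $\ell_v$ the loss at $v$.

Evaluate all these functions along the single path $B$. Let $\kappa_v$ be the product of $1-\ell_u$ over the strict ancestors $u$ of $v$, and put $F_v(r)=\kappa_vh_v(r,B_r)\le1$. Then $F$ is a \emph{flow}: each $F_v$ is a nonnegative martingale during the life of $v$, and $F_v=F_{v1}+F_{v2}$ when $v$ splits.

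Under $\PP$, let $V$ be a uniform leaf independent of $B$. Let $V_r$ be its ancestor at time $r$, taken right-continuous, and let $k(r)$ be the generation of $V_r$. Let $(\mathcal G_r)$ be the filtration of $(V_r,B_r)$. We write $h_r,\kappa_r,F_r$ for the values at $v=V_r$. The flow property says that $2^{k(r)}F_r$ is a martingale. The \emph{spine measure} $\Q$ has density $2^{k(r)}F_r/h_0$ on $\mathcal G_r$. Under $\Q$,
\[
dB_r=g_r\,dr+dW_r,\qquad g_r=\nabla\log h_{V_r}(r,B_r),
\]
where $W$ is a Brownian motion. Since $\frac12\E_\Q\int|g|^2dr$ is at most the relative entropy of $\Q$, we have $\E_\Q\int|g|^2dr\le2\log(2^D/h_0)<\infty$. Given the past at a stopping time before $r_*$, the future under $\Q$ is the spine of the remaining subtree. Finally, set
\[
\tau=r_*\wedge\inf\{r:\kappa_r<1/2\},\qquad O_j(r)=\int_0^r\one\{h_u\ge e^{-j}\}|g_u|^2du\quad(j\in\R).
\]
Thus $\kappa\ge1/4$ on $[0,\tau]$. The key step, Lemma \ref{l4}, shows that convexity forces $\E_\Q O_j(\tau)$ to grow subexponentially in $j$.

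\begin{thebibliography}{99}\small
\bibitem{BH} Benjamini, Y. and Hochberg, Y. (1995). Controlling the false discovery rate: a practical and powerful approach to multiple testing. \emph{J. Roy. Statist. Soc. B} 57.
\bibitem{BY} Benjamini, Y. and Yekutieli, D. (2001). The control of the false discovery rate in multiple testing under dependency. \emph{Ann. Statist.} 29.
\bibitem{Dob} Dobriban, E. (2026). The Benjamini--Hochberg procedure can fail to control the FDR for correlated two-sided Gaussian tests. arXiv:2607.12208.
\bibitem{EL} Eldan, R. and Lee, J. R. (2018). Regularization under diffusion and anticoncentration of the information content. \emph{Duke Math. J.} 167.
\bibitem{Hommel} Hommel, G. (1983). Tests of the overall hypothesis for arbitrary dependence structures. \emph{Biom. J.} 25.
\bibitem{Knopf} Knopf, P. M. (1987). Maximal functions on the unit $n$-sphere. \emph{Pacific J. Math.} 129.
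\bibitem{Lehec} Lehec, J. (2016). Regularization in $L_1$ for the Ornstein--Uhlenbeck semigroup. \emph{Ann. Fac. Sci. Toulouse Math.} 25.
\bibitem{Lei} Lei, L. (2026). How much can Gaussian dependence inflate the Benjamini--Hochberg procedure's FDR? arXiv:2607.14812.
\bibitem{Li} Li, H.-Q. (2013). Remark on ``Maximal functions on the unit $n$-sphere'' by Peter M. Knopf. \emph{Pacific J. Math.} 263.
\bibitem{Lyons} Lyons, R. (1992). Random walks, capacity and percolation on trees. \emph{Ann. Probab.} 20.
\bibitem{LPP} Lyons, R., Pemantle, R. and Peres, Y. (1995). Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. \emph{Ann. Probab.} 23.
\bibitem{NT} Naor, A. and Tao, T. (2010). Random martingales and localization of maximal inequalities. \emph{J. Funct. Anal.} 259.
\bibitem{Pierre} Pierre, M. (1983). Parabolic capacity and Sobolev spaces. \emph{SIAM J. Math. Anal.} 14.
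\bibitem{Sarkar} Sarkar, S. K. (1998). Some probability inequalities for ordered MTP$_2$ random variables: a proof of the Simes conjecture. \emph{Ann. Statist.} 26.
\bibitem{Simes} Simes, R. J. (1986). An improved Bonferroni procedure for multiple tests of significance. \emph{Biometrika} 73.
\bibitem{SpSt} Spector, D. and Stockdale, C. B. (2026). The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$. arXiv:2609.05377.
\bibitem{Stein} Stein, E. M. (1961). On limits of sequences of operators. \emph{Ann. of Math.} 74.
\bibitem{SS} Stein, E. M. and Str\"omberg, J.-O. (1983). Behavior of maximal functions in $\R^n$ for large $n$. \emph{Ark. Mat.} 21.
\bibitem{Su} Su, W. J. (2018). The FDR-linking theorem. arXiv:1812.08965.
\bibitem{Wei} Wei, Z. (2026). Uniform FDR consistency of the Benjamini--Hochberg procedure under Gaussian dependence. arXiv:2611.40273.
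\bibitem{Zhang} Zhang, X. (2026). Exact Simes inequalities for two-sided Gaussian tests. arXiv:2611.02513.
\end{thebibliography}

\appendix
\section{Proofs of Theorems \ref{t1}--\ref{t3}, Corollary \ref{cor1}, and Propositions \ref{p1}--\ref{p2}}\label{appA}

\subsection{Proof of Theorem \ref{t1}}

Condition on the $v_j$ and put $\mu=\sum_{j\in\mathcal H_0}w_j(\delta_{v_j}+\delta_{-v_j})$. A cap of radius $\theta$ has measure $\bar F_\nu(\sqrt\nu\cot\theta)$. Hence $P_j\le t$ implies that $v_j$ or $-v_j$ lies in the cap of measure $t$ centered at $\Xi$. The inequality now follows from Theorem \ref{t2}. For the Simes test, take $w_j=1/m$ and $y=1/\alpha$. \qed

\subsection{Proof of Corollary \ref{cor1}}

If $\mathrm{FDP}\ge x$, then at $t=\alpha\widehat k/m$ we have $m^{-1}\sum_{j\in\mathcal H_0}\one\{P_j\le t\}\ge xt/\alpha$. Theorem \ref{t1} gives the tail bound. Integrating $\min(1,u/x)$ over $(0,1]$ gives the FDR bound. \qed

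\subsection{Proof of Theorem \ref{t2}}

\textit{Reductions.} For bounded $d$, the Vitali covering lemma suffices, so let $d$ be large. By mollification and Fatou's lemma, it suffices to treat $\mu=f\sigma_d$. Write $M_\Theta f$ for the maximal function with radii restricted to a set $\Theta$.

We use the following case of the localization theorem \cite[Theorem 1.2]{NT}. Suppose that, in a metric measure space, enlarging any radius by the factor $1+1/d$ increases the measure of the ball by a factor of at most $5$. Then the weak $(1,1)$ norm of the centered maximal operator is at most $C(1+\sup_\theta\|M_{[\theta,d\theta]}\|_{L^1\to L^{1,\infty}})$. The hypothesis holds on $S^d$ because $\theta^{-d}\sigma_d(B(x,\theta))$ is nonincreasing.

By monotone convergence and density, we may therefore take $\Theta$ finite with $\max\Theta\le d\min\Theta$, and $f\ge0$ smooth. Put $z=\int f\,d\sigma_d$. We will show that for $z$ below an absolute constant,
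\begin{equation}\label{small}
\sigma_d\{M_\Theta f\ge1\}\le C\big(z+d^{-1}\log d\big).
\end{equation}
To see that this suffices, let $f$ have any mass $z$, and suppose $p=\sigma_d\{M_\Theta f\ge1\}>0$. The sum of $\lceil1/p\rceil$ independent random rotations of $f$ has mass at most $2z/p$. For some realization, its level set has measure at least $1/2$. For large $d$, \eqref{small} then forces $2z/p\ge c$, which is the desired bound.

\medskip\noindent\textit{Proof of \eqref{small}.} Index caps by $s$, where $e^{-s}$ is their measure and $\theta(s)$ their radius. Caps with $s<2$ have average at most $e^2z<1$ and can be ignored. The remaining radii correspond to points of an interval $[s_0,s_1]$ with $s_0\ge2$ and $s_1-s_0\le d\log d$. Let $\lambda=-ds/d\theta$, and define a new time by
\[
t(s)=d\int_s^\infty\lambda(u)^{-2}du .
\]
By Lemma \ref{l6}, $t(s)\le-\log\cos\theta(s)\le C\log d$. In particular $t\wedge1\le C\sin^2\theta$. The same lemma shows that $\beta=\lambda/\sin\theta$ satisfies
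\begin{equation}\label{beta}
\beta\le Cd/\sin^2\theta\le Cd/(t\wedge1).
\end{equation}

Put $n=d+1$. Fix a smooth positive function $\varsigma$ on $[0,\infty)$ that is constant near $0$ and equals the identity on $[1/2,\infty)$. The map $\pi(x)=x/\{\sqrt n\,\varsigma(|x|/\sqrt n)\}$ equals $x/|x|$ for $|x|\ge\sqrt n/2$, and
\[
|\pi(x+\zeta)+\pi(x-\zeta)-2\pi(x)|\le C|\zeta|^2/n .
\]
With $\Gamma(u)=\log(1+e^{2u})$ and $t=t(s)$, define
\[
A_t(x)=2e^s\int\Gamma\big(\beta(s)\{\pi(x)\cdot v-\cos\theta(s)\}\big)f(v)\,d\sigma_d(v).
\]
The function $\Gamma$ is increasing and convex, and $\log\Gamma$ is $2$-Lipschitz. Thus \eqref{beta} gives Condition \ref{c2} with an absolute $\Lambda$, where $\mathcal T$ is the set of times corresponding to $\Theta$. Since $2\Gamma(0)\ge1$,
\begin{equation}\label{lift}
\sigma_d\{M_\Theta f\ge1\}\le2\gamma\{\max_{t\in\mathcal T}A_t\ge1\}.
\end{equation}

Let $b$ and $U_s$ be as in Section \ref{secB7}. Under $\sigma_d$, the inner product with a fixed unit vector has a log-concave density, so $b$ is a convex function of this inner product. Its tangent line at $b=s$ gives $\beta(s)\{x\cdot v-\cos\theta(s)\}\le b-s$ for $x,v\in S^d$. Also $\Gamma(u)\le Ce^uK_1(u)$. Therefore
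\[
A_t(x)\le C\{U_s(x/|x|)+z\}\qquad\text{for }|x|\ge\sqrt n/2 .
\]
Let $0\le\chi\le1$ be a fixed smooth function of $|x|^2/n$ that equals one on $[3/4,3/2]$ and vanishes outside $[1/2,2]$. For a large constant $C_0$ and small $z$, the function
\[
\phi_t(x)=C_0\,\chi\,\psi\big(U_s(x/|x|)\big)+1-\chi
\]
is at least one on $\{A_t\ge1/4\}$. Its mean is at most $C(z+1/n)$.

In the notation of Lemma \ref{l7},
\[
\partial_s\psi(U)=-\dv\big(\psi'(U)J/\lambda\big)-2wJ\cdot\nabla U/\lambda+\psi'(U)q .
\]
For a tangent field $Z$ on $S^d$, we have $\dv_\gamma\{\chi|x|Z(x/|x|)\}=\chi\,(\dv Z)(x/|x|)$. Since $t'(s)=-d/\lambda^2$, Condition \ref{c3} holds with
\[
Y=C_0\chi|x|\,\psi'(U)\lambda J/d,\qquad R=C_0\chi\,(\lambda^2/d)\{2wJ\cdot\nabla U/\lambda-\psi'(U)q\}.
\]
Using $\psi'(U)^2\le w$ and $|\nabla\chi|^2\le C/n$, we obtain
\[
\mathcal E\le Cz+\frac{C\log d}d+C\int_{s_0}^{s_1}\!\!\int\big(w|J|^2+w|\nabla U|^2/\lambda^2+|q|\big)\,d\sigma_d\,ds .
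\]
Lemma \ref{l7} bounds the last term by $Cz$. Theorem \ref{t3} and \eqref{lift} now give \eqref{small}. \qed

\subsection{Proof of Theorem \ref{t3}}

We may assume that $\mathcal E$ is below a small absolute constant. We first remove $R$. Let $p\ge0$ solve
\[
\partial_tp=\dv_\gamma\nabla p+|R|+|\nabla\phi-Y|^2,\qquad p_{t_0}=0 .
\]
Then $\int p_t\,d\gamma\le C\mathcal E$. Differentiating $\int\psi(p_t)\,d\gamma$ gives $\iint|\psi''(p)||\nabla p|^2\le C\mathcal E$. Put $\bar\phi=2\psi(\phi+p)$ and $\bar Y=2\psi'(\phi+p)(Y+\nabla p)$. The inequalities
\[
(\nabla\phi+\nabla p)\cdot(Y+\nabla p)\ge-|\nabla\phi-Y|^2/4,\qquad|\psi''|\le2\psi'
\]
yield $\partial_t\bar\phi\ge\dv_\gamma\bar Y$. Continue $\bar\phi$ beyond $t_1$ by the Ornstein--Uhlenbeck semigroup, with $\bar Y=\nabla\bar\phi$. Then \eqref{weak} holds on $[t_0,\infty)$, and $\bar\phi_t\ge1$ on $\{A_t\ge1/4\}$. Since $(\psi')^2\le|\psi''|$ and $\bar\phi\le2$,
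\begin{equation}\label{bar}
\sup_t\int\bar\phi_t\,d\gamma+\int_{t_0}^\infty\!\!\int(|\nabla\bar\phi|^2+|\bar Y|^2)\,d\gamma\,dt\le C\mathcal E\le1/2 .
\end{equation}

Consider the times in $\mathcal T\cap(0,1]$. Take a dyadic tree so deep that they lie in distinct leaves, none of them the leftmost. Give these leaves the targets $\{A_t\ge1/4\}$, and give the others empty targets. The particle $I_k=(2^{-k},2^{1-k}]$ is born at time $r_k$, when the remaining time is $2^{-k}$. Put
\[
p_k=\PP\big(\max_{t\in\mathcal T\cap I_k}A_t(B_1)\ge1\mid B_{r_k}\big),\qquad q_k=h_{I_k}(r_k,B_{r_k}).
\]
Condition \ref{c2}, Brownian scaling, and Proposition \ref{p1} give $p_k\le C_\Lambda q_k$. Hence
\begin{align*}
\gamma\Big\{\max_{t\in\mathcal T\cap(0,1]}A_t\ge1\Big\}
&\le\PP\Big(\sum_kp_k>1\Big)+\E\sum_kp_k\one\Big\{\sum_{i\le k}p_i\le1\Big\}\\
&\le C_\Lambda\E\min\Big(1,\sum_kq_k\Big)\le C_\Lambda\E\Big[1-\prod_k(1-q_k)\Big],
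\end{align*}
where $C_\Lambda$ has been enlarged. The last expectation equals $h_0$, because the subtrees of the $I_k$ are independent given the leftmost line of descent. Let $D\to\infty$ and apply Proposition \ref{p2} to $\bar\phi$.

The same argument applies to each interval $(i,i+1]$ after a time shift, and it uses $\bar\phi$ only on $(i,i+2]$. Summing over $i$ and using \eqref{bar} completes the proof. \qed

\subsection{Proof of Proposition \ref{p1}}

Let $p$ and $q$ be the probabilities on the left and right sides. Add one Brownian coordinate $y$ started at zero, and for $0<\epsilon<1$ take
\[
S_v=\{(x,y):A_v(x)e^{\epsilon y}\ge1/2\}.
\]
For a displacement $(\zeta,\zeta')$, we have
\[
\max_\pm A_v(x\pm\zeta)e^{\pm\epsilon\zeta'}\ge\frac{e^{-\Lambda|\zeta|^2}A_v(x)}{\cosh(\epsilon\zeta')}\ge e^{-(\Lambda+1)|(\zeta,\zeta')|^2}A_v(x).
\]
Hence Condition \ref{c4} below holds with $\eta^2=\epsilon/(\Lambda+1)$ and with $\mathbf e$ the new coordinate direction. By \eqref{tail}, the last coordinate of some leaf exceeds $\epsilon^{-1}\log2$ with probability at most $Ce^{-c/\epsilon^2}$. Lemma \ref{l5} gives
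\[
p/2\le L(\eta)\big(q+Ce^{-c/\epsilon^2}\big),\qquad L(\eta)=\exp\{C\log^2(2/\eta)\}.
\]
Choosing $\epsilon$ small in terms of $\Lambda$ gives $p\le2L(\eta)q+1/4$.

If $p>0$, apply this inequality on $(\R^n)^k$ to the $\Lambda$-convex functions $\max_{i\le k}A_v(x_i)$, with $k=\lceil1/p\rceil\le2/p$. We obtain $1-e^{-1}\le2L(\eta)kq+1/4$. Thus $p\le11L(\eta)q$. \qed

\subsection{Proof of Proposition \ref{p2}}

For large $D$, give the leaf containing $t\in\mathcal T$ the target $\{\phi_t\ge1\}$. Give the other leaves empty targets, and ignore particles with $h_v\equiv0$. Let $|v|$ be the length of the interval $v$ and $t_v$ its right endpoint. The life of $v$ has length between $|v|/2$ and $|v|$. Let $\phi_v$ be the average of $\phi_t$ over $(t_v,t_v+|v|]$, and put $v^*=(t_v,t_v+3|v|]\cap(0,2]$. Define
\[
a_v'=\Big(\int_{\text{life of }v}\kappa_v^2|\nabla h_v|^2dr\Big)^{1/2},\qquad
L_v=\sum_{u\supsetneq v}\Big(\frac{|v|}{|u|}\Big)^{1/2}\ell_u,\qquad a_v''=\bar F_v\sqrt{L_v},
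\]
where $\bar F_v$ is the average of $F_v$ over the life of $v$. Put $a_v=a_v'+a_v''$ and
\[
\mathbf a(t)=\sum_v|v|^{-1/2}a_v\one_{v^*}(t).
\]
The proposition follows by Cauchy--Schwarz from the two estimates
\begin{gather}
h_0/2-o(1)\le C\,\E\int\mathbf a(t)\,(|\nabla\phi_t|+|Y_t|)(B_1)\,dt,\label{pair}\\
\E\int\mathbf a(t)^2dt\le Ch_0 .\label{orth}
\end{gather}

\noindent\textit{Proof of \eqref{pair}.} At the birth of $v$, the function $h_v$ is the Gaussian smoothing of a $[0,1]$-valued function, with variance at least $|v|/2$. Hence $|\nabla h_v|^2\le2h_v/|v|$. If $h_{u1}\le h_{u2}$, then
\[
|\nabla\ell_u|\le|\nabla h_{u1}|+(h_{u1}/h_{u2})^2|\nabla h_{u2}|\le C(\ell_u/|u|)^{1/2}.
\]
Write $B_r$ as $rB_1$ plus an independent bridge, and differentiate with respect to $B_1$. For $r<1$, the function $G(x)=\E[F_v(r)\mid B_1=x]$ is bounded and Lipschitz, and
\begin{equation}\label{grad}
|\nabla G(B_1)|\le\E\big[\kappa_v|\nabla h_v(r,B_r)|+CF_v(r)(L_v/|v|)^{1/2}\bigm|B_1\big].
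\end{equation}

Let $u$ be the parent of $v$, with $u=v$ for the root. Let $\Phi_r$ interpolate linearly from $\phi_u$ to $\phi_v$ during the life of $v$. By the Clark--Ocone formula,
\[
\frac d{dr}\E[F_v(r)\Phi_r(B_1)]=\E[\kappa_v\nabla h_v\cdot\nabla\Phi_r(B_1)]+\E[F_v(r)\,\partial_r\Phi_r(B_1)].
\]
The windows defining $\phi_v$ and $\phi_u$ lie in $v^*$. A uniform point of the first is stochastically smaller than a uniform point of the second. Hence \eqref{weak} gives
\[
\int G(\phi_v-\phi_u)\,d\gamma\le\int_{v^*}\!\int|\nabla G||Y_t|\,d\gamma\,dt .
\]
Together with \eqref{grad}, this shows that $\E[F_v(r)\Phi_r(B_1)]$ increases over the life of $v$ by at most
\[
C\,\E\Big[|v|^{-1/2}a_v\int_{v^*}(|\nabla\phi_t|+|Y_t|)(B_1)\,dt\Big].
\]
Sum over $v$. The increments telescope because $F$ is a flow. The initial term is $h_0\int\phi_\emptyset\,d\gamma\le h_0/2$. The final terms sum to at least $h_0-o(1)$: for each of the finitely many $t\in\mathcal T$, the leaf $v\ni t$ has $F_v(1)$ supported on $\{\phi_t(B_1)\ge1\}$, and $\phi_v\to\phi_t$ in $L^1(\gamma)$. This proves \eqref{pair}.

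\medskip\noindent\textit{Proof of \eqref{orth}.} Along any line of descent, $\sum_u\kappa_u^{1/2}\ell_u\le2$ by telescoping. Since $\bar F_v\le\kappa_v$,
\begin{equation}\label{second}
\sum_v\E[\bar F_v^{3/2}L_v]\le h_0\,\E_\Q\sum_{v\supseteq V}\kappa_v^{1/2}L_v\le Ch_0 .
\end{equation}
With Lemma \ref{l1}, this gives $\sum_v\E a_v^2\le Ch_0$.

For $j\ge1$, let $\mathcal D_j(u)$ be the descendants of $u$ that are $j$ generations later. Let $\E_u$ denote expectation given $B$ up to the time $u$ splits. Put $Z_{u,j}=\E_u\sum_{v\in\mathcal D_j(u)}a_v=Z'_{u,j}+Z''_{u,j}$, according to the two parts of $a_v$. We claim that
\begin{equation}\label{Z}
\sum_u\E Z_{u,j}^2\le Cj2^{j/2}h_0 .
\end{equation}
The flow property gives $\E_u\sum_{\mathcal D_j(u)}\bar F_v\le1$, so $\E_u\sum_{\mathcal D_j(u)}\bar F_v^{1/2}\le2^{j/2}$. By Cauchy--Schwarz,
\[
(Z''_{u,j})^2\le2^{j/2}\,\E_u\sum_{v\in\mathcal D_j(u)}\bar F_v^{3/2}L_v ,
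\]
and \eqref{second} handles this part.

For the other part, let $f_v$ be the value of $F_v$ at birth, and let $e_v$ be the conditional mean of $(a_v')^2$ at birth. Since $a_v'$ is the square function of a nonnegative martingale, the Burkholder--Davis--Gundy and Ville inequalities bound its conditional $L^{6/7}$ quasi-norm by $Cf_v$. H\"older's inequality then bounds its conditional mean by
\[
\min\big(e_v^{1/2},\,Cf_v^{3/4}e_v^{1/8}\big).
\]
The expected sum of these bounds is unchanged if each $v$ is evaluated along its own ancestral path in a branching motion that continues $B$ from the split of $u$. In that motion, put $e=\sum e_v$ and $\Pi=\sum_{v\ne v'}f_vf_{v'}$, with sums over $\mathcal D_j(u)$. After a largest $f_v$ is removed, the remaining ones sum to at most $\Pi^{1/2}$. Use the first bound for the removed particle and the second for the others. By H\"older's inequality, the sum is at most
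\[
e^{1/2}+C2^{j/8}\Pi^{3/8}e^{1/8}\le C2^{j/8}(e+\Pi)^{1/2}.
\]
Different subtrees are conditionally independent. Hence the mean of $\Pi$ is $2\sum_w\E_u[f_{w1}f_{w2}]$, where $w$ ranges over $u$ and its descendants fewer than $j$ generations later. Each $w$ occurs for at most $j$ choices of $u$. Lemma \ref{l1} gives $\sum_u\E(Z'_{u,j})^2\le Cj2^{j/4}h_0$, which proves \eqref{Z}.

Now expand the square in \eqref{orth}. A pair $u,v$ whose generations differ by $j\ge0$, with $v$ the later one, contributes at most $3\cdot2^{-j/2}\E[a_ua_v]$. It contributes only if the ancestor of $v$ in the generation of $u$ is within three intervals of $u$. For $j\ge1$, the variable $a_u$ is known when that generation splits. Cauchy--Schwarz and \eqref{Z} give
\[
\E\int\mathbf a^2dt\le Ch_0+C\sum_{j\ge1}2^{-j/2}h_0^{1/2}(j2^{j/2}h_0)^{1/2}\le Ch_0 .
\]
This completes the proof. \qed

\section{Key lemmas and their proofs}\label{appB}

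Lemmas \ref{l1}--\ref{l5} use the notation of Section \ref{sec32}. Lemmas \ref{l3}--\ref{l5} also assume the following property of the targets.

\begin{condi}\label{c4}
There are a unit vector $\mathbf e$ and a number $0<\eta\le1$ such that, whenever $x\in S_v$, $0\le\delta\le1$, and $|\zeta|^2\le\eta^2\delta$, at least one of the points $x\pm\zeta+\delta\mathbf e$ lies in $S_v$.
\end{condi}

Running the same branching increments from the three starting points gives, for such $\zeta$ and $\delta$,
\begin{equation}\label{mid}
h_v(r,x+\zeta+\delta\mathbf e)+h_v(r,x-\zeta+\delta\mathbf e)\ge h_v(r,x).
\end{equation}
We also record a tail bound. Since $r_{k+1}-r_k\le2^{-k}$, for $x\ge C$ we have
\begin{equation}\label{tail}
\sum_k2^k\,\PP\Big(\sup_{r_k\le r\le r_{k+1}}|\mathbf e\cdot(B_r-B_{r_k})|>2^{-k/4}x/7\Big)\le Ce^{-cx^2}.
\end{equation}
The thresholds in \eqref{tail} sum to less than $x$.

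\subsection{Lemma \ref{l1} and its proof}

\begin{lemma}\label{l1}
Let $f_v$ be the value of $F_v$ at birth. Then $\sum_v\E[f_{v1}f_{v2}]\le h_0$, and
\[
\sum_v\E\int\kappa_v^2|\nabla h_v|^2dr=h_0\,\E_\Q\int F_r|g_r|^2dr\le3h_0 .
\]
\end{lemma}

\begin{proof}
When $v$ splits, $f_{v1}f_{v2}=\kappa_v\ell_v(1-\ell_v)F_v$. Along the spine, $\sum_v\kappa_v\ell_v\le1$. This gives the first bound. Summing the increments of $F_v^2$ over the tree gives
\[
\sum_{\text{leaves}}\E F_v(r_*)^2=h_0^2+\sum_v\E\int\kappa_v^2|\nabla h_v|^2dr-2\sum_v\E[f_{v1}f_{v2}].
\]
The left side is at most $h_0$, which gives the second bound.
\end{proof}

\subsection{Lemma \ref{l2} and its proof}

\begin{lemma}\label{l2}
Let $G$ be a flow up to a stopping time $\rho$, with $G_\rho\le h_\rho$. Assume that on $\{G_\rho>0\}$, the sum of $\ell(G_{v1},G_{v2})$ over the splits of $(V_r)$ up to time $\rho$ is at most $1/2$. Then $h_r\ge G_r/2$ for all $r\le\rho$.
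\end{lemma}

\begin{proof}
Define $H$ backward from $H_\rho=G_\rho$. Between splits let it be a martingale, and at a split let $H_v=H_{v1}+H_{v2}-H_{v1}H_{v2}$. Backward induction gives $H\le\min(h,G)$. Multiplying $H$ by the product of $1-\ell(H_{u1},H_{u2})$ over the past splits produces a flow. By monotonicity of $\ell$, the value of this flow at $\rho$ is at least $G_\rho/2$. It is therefore at least $G/2$ at all earlier times, and it is at most $h$.
\end{proof}

\subsection{Lemma \ref{l3} and its proof}

The next lemma says that a spine which lingers at one level has a fair chance of reaching a much higher level.

\begin{lemma}\label{l3}
There are absolute constants $C_*,c_*>0$ with the following property. Assume Condition \ref{c4}. Let $j\ge0$, $h_0\ge e^{-j}$, $a\ge\sqrt{1+j}$, and $N_1\ge N_0:=C_*a^3/\eta^2$. Put
\[
\rho=r_*\wedge\inf\{r:O_j(r)\ge N_0\},\qquad\rho'=\tau\wedge\inf\{r:O_j(r)\ge3N_1\}.
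\]
Let $\mathcal A$ be the event that $\rho<r_*$, that $O_{j+a+C_*}(\rho)\le N_1$, and that the losses along the spine up to $\rho$ sum to at most $e^{-a}$. Let
\[
\mathcal S=\{\rho'=\tau\}\cup\{O_{j-a+C_*}(\rho')\ge1\}.
\]
If $\Q(\mathcal A)\ge1/2$, then $\Q(\mathcal S)\ge c_*$.
\end{lemma}

\begin{proof}
We take $C_*\ge400$. The constants $C_1,\dots,C_4$ below do not depend on $C_*$.

\medskip\noindent\textit{Step 1: two opposite perturbations.} Let $\vartheta$ be the piecewise linear function on $[0,N_0]$ with values $0,a,a,-a,-a,0$ at the multiples of $N_0/5$. Put
\[
u_r^0=\vartheta'(O_j(r))\,\one\{h_r\ge e^{-j},\ r\le\rho\}\,g_r .
\]
Then $\int|u^0|^2dr\le100a^2/N_0\le\eta^2/(4a)$, and $\int_0^ru^0\cdot g=\vartheta(O_j(r))$ for $r\le\rho$.

Approximate $u^0$ in $L^2(\Q\times dr)$ by a bounded adapted step process $u$, and switch $u$ off before any step that would make $\int|u|^2dr$ exceed $\eta^2/a$. Since $\int|g|^2dr<\infty$, we can arrange that, with $\Q$-probability at least $0.99$,
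\[
\sup_{r\le\rho}\Big|\int_0^ru\cdot g-\vartheta(O_j(r))\Big|\le1 .
\]
Define
\[
u^\pm=\pm u+\mathbf e/a,\qquad B_r^\pm=B_r+\int_0^ru^\pm,\qquad
D_r^\pm=\exp\Big(-\int_0^ru^\pm\cdot dB-\frac12\int_0^r|u^\pm|^2\Big).
\]
Since $u$ is a step process, the maps $(V,B)\mapsto(V,B^\pm)$ are bijections that preserve the filtration. By Girsanov's theorem, the pair $(V,B^\pm)$ has law $\PP$ under $D^\pm_{r_*}\PP$.

During generation $k$, the density of $\Q$ is at most $2^ke^j$. Hence \eqref{tail} shows that $\sup_r|\mathbf e\cdot(B_r-B_0)|\le Ca$ with $\Q$-probability at least $0.99$. Also $\int|u^\pm|^2dr\le4$. Substitute $dB=g\,dr+dW$ in $\int u\cdot dB$ and use Doob's inequality. With $\Q$-probability at least $0.9$, for both signs,
\begin{equation}\label{offset}
\big|\log D^\pm_r\pm\vartheta(O_j(r))\big|\le C_1\qquad(r\le\rho).
\end{equation}

At time $\rho$, inequality \eqref{mid} applies with $\zeta=\int_0^\rho u$ and $\delta=\rho/a$. There are therefore a fixed sign and an event $\mathcal A'\subset\mathcal A$ in $\mathcal G_\rho$, with $\Q(\mathcal A')\ge0.2$, on which \eqref{offset} holds and $\tilde h_\rho\ge h_\rho/2$. Here and below, a tilde means evaluation at $(V,B^\pm)$ for this sign, and $D_r=D_r^\pm$. Note that $\kappa\ge1-e^{-a}\ge1/2$ up to time $\rho$ on $\mathcal A$.

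\medskip\noindent\textit{Step 2: a lower bound along the perturbed path.} Under $D_{r_*}\PP$, the process
\[
G_r=\frac{F_r\,\Q(\mathcal A'\mid\mathcal G_r)}{2e^{C_1}D_r}
\]
is a flow. It vanishes at time $\rho$ outside $\mathcal A'$. On $\mathcal A'$, we have $G_\rho\le h_\rho/2\le\tilde h_\rho$, because $\vartheta(N_0)=0$. Also, at each split up to $\rho$,
\[
\ell(G_{v1},G_{v2})\le\frac{\ell_v}{2e^{C_1}D_r}\le\frac{e^a\ell_v}2,
\]
and these terms sum to at most $1/2$. Lemma \ref{l2}, applied to $(V,B^\pm)$, gives $\tilde h_r\ge G_r/2$ for $r\le\rho$. By optional stopping, the part of $\mathcal A'$ on which $\Q(\mathcal A'\mid\mathcal G_r)$ ever falls below $0.01$ has probability at most $0.01$. On the rest of $\mathcal A'$,
\begin{equation}\label{lower}
\tilde h_r\ge cF_r/D_r\qquad(r\le\rho).
\end{equation}

\noindent\textit{Step 3: comparison of the two spines.} Let $\tilde\Q$ be the measure under which $(V,B^\pm)$ has law $\Q$. For $r<r_*$, its density with respect to $\Q$ on $\mathcal G_r$ is the positive martingale
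\[
Z_r=\tilde\kappa_r\tilde h_rD_r/F_r .
\]
Between splits, $dZ=Z\,\Delta\cdot dW$ with $\Delta=\tilde g-g-u^\pm$. It\^o's formula, with concavity at the splits, gives $\E_\Q\int\sqrt Z\,|\Delta|^2dr\le8$. Also $\Q(\sup Z>100)\le0.01$.

Combine these bounds with \eqref{offset}, \eqref{lower}, and $\tilde\kappa\ge1/4$ on $[0,\tilde\tau]$. On a subset of $\mathcal A'$ of $\Q$-probability at least $0.1$, for all $r\le\rho\wedge\tilde\tau$,
\[
Z_r\ge1/C_2,\qquad\big|\log\tilde h_r-\log h_r\mp\vartheta(O_j(r))\big|\le C_3,\qquad\int_0^r|\tilde g-g|^2\le C_4 .
\]
Choose $C_*\ge\max\{C_3,10(C_4+1)\}$. On this subset,
\[
\tilde O_j(\rho\wedge\tilde\tau)\le2O_{j+a+C_*}(\rho)+2C_4<3N_1 .
\]
If moreover $\rho<\tilde\tau$, then the stretch on which $\pm\vartheta=a$ gives
\[
\tilde O_{j-a+C_*}(\rho)\ge N_0/10-C_4\ge1 .
\]
Let $\mathcal B$ be the event that, at time $\rho\wedge\tilde\tau<r_*$, we have $Z\ge1/C_2$, $\tilde O_j<3N_1$, and either $\tilde\tau\le\rho$ or $\tilde O_{j-a+C_*}\ge1$. This event belongs to $\mathcal G_{\rho\wedge\tilde\tau}$, satisfies $\Q(\mathcal B)\ge0.1$, and implies $(V,B^\pm)\in\mathcal S$. Hence $\Q(\mathcal S)\ge\tilde\Q(\mathcal B)\ge0.1/C_2$.
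\end{proof}

\subsection{Lemma \ref{l4} and its proof}

\begin{lemma}\label{l4}
Under Condition \ref{c4}, for all $j\ge0$,
\[
N(j):=\E_\Q O_j(\tau)\le\exp\{C\log^2(2/\eta)+j^{0.9}\}.
\]
\end{lemma}

\begin{proof}
The function $N$ is bounded, so $K=\sup_{j\ge0}N(j)e^{-j^{0.9}}$ is finite. We may assume $K\ge1$. Choose $j$ with $N(j)\ge Ke^{j^{0.9}}/2$. Lemma \ref{l1} gives $N(j)\le6e^j$, so $K\le12e^j$. It therefore suffices to rule out $j>C_5\log^2(2/\eta)$ for a large constant $C_5$.

For such $j$, take $a=j^{0.8}$, $N_0=C_*a^3/\eta^2$, and
\[
N_1=8N_0\,N(j+a+C_*)/N(j).
\]
For each $i\ge0$, start a trial at time $\inf\{r:O_j(r)>iN_0\}$, provided this time precedes $\tau$. By right-continuity, $h\ge e^{-j}$ at each start. The expected number $T$ of trials satisfies
\[
T\ge N(j)/N_0\ge8(1+e^a).
\]
Let $\mathcal A_i$ and $\mathcal S_i$ be the events of Lemma \ref{l3} for the subtree seen at the $i$th start.

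The time intervals that define the $\mathcal A_i$ do not overlap. At most one of them fails to end before $\tau$. The losses before $\tau$ sum to at most $\log2$, so at most $e^a$ of the others violate the bound on the losses. The expected number of the others that violate the occupation bound is at most $N(j+a+C_*)/N_1\le T/8$. Hence the expected number of trials in which $\mathcal A_i$ fails is at most $T/4$.

It follows that, in expectation, at least $T/2$ trials start with $\mathcal A_i$ having conditional probability at least $1/2$. By Lemma \ref{l3}, the expected number of trials in which $\mathcal S_i$ occurs is at least $c_*T/2$.

On $\mathcal S_i$, consider the time window in which $O_j\in[iN_0,iN_0+3N_1]$. Either it contains $\tau$, or $O_{j-a+C_*}$ increases by at least one in it before $\tau$. Each time belongs to at most $4N_1/N_0$ such windows. Therefore
\[
c_*T/2\le(4N_1/N_0)\{1+N(j-a+C_*)\},
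\]
and so
\[
N(j)^2\le CN_0\,N(j+a+C_*)\{1+N(j-a+C_*)\}.
\]
By the choice of $j$, this implies
\[
2j^{0.9}-(j+a+C_*)^{0.9}-(j-a+C_*)^{0.9}\le\log(Cj^{2.4}/\eta^2).
\]
The left side is $(0.09+o(1))\sqrt j$ as $j\to\infty$. This is a contradiction when $C_5$ is large.
\end{proof}

\subsection{Lemma \ref{l5} and its proof}

\begin{lemma}\label{l5}
Under Condition \ref{c4}, $\PP(B_{r_*}\in\bigcup_vS_v)\le\exp\{C\log^2(2/\eta)\}\,h_0$.
\end{lemma}

\begin{proof}
Let $p_v(r,x)$ be the probability that a single Brownian motion started at $(r,x)$ ends in the union of the targets below $v$. Let $L\le2^D$ be the least constant such that $p_v\le Lh_v$ for all $v,r,x$.

Summing Lemma \ref{l4} over unit ranges of $\log h$ gives a number $\theta$, depending only on $\eta$, such that
\[
\exp\{-C\log^2(2/\eta)\}\le\theta\le0.01,\qquad\E_\Q\int_0^\tau h_r\one\{h_r\le\theta\}|g_r|^2dr\le0.01 .
\]
Suppose $h_0<\theta$, and let $\rho=\tau\wedge\inf\{r:h_r\ge\theta\}$. Write $\langle Z\rangle=\E[2^{k(\rho)}Z]$. Let $\Omega$ be the expected sum of $h_{v1}h_{v2}$ over all splits in the tree that occur no later than $\rho$ on their line of descent. Then
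\[
\langle h_\rho\rangle=h_0+\Omega,\qquad\langle\kappa_\rho h_\rho\rangle=h_0 .
\]
At these splits $h_v\le\theta$, so $h_v^2-h_{v1}^2-h_{v2}^2\ge h_{v1}h_{v2}$. Sum the increments of $h_v^2$, and use $\kappa\ge1/2$ before $\tau$. This gives
\[
\Omega\le h_0^2+2h_0\,\E_\Q\int_0^\rho h_r|g_r|^2dr\le0.03h_0 .
\]
Consequently $\langle h_\rho\one\{\kappa_\rho<1/2\}\rangle\le2\Omega\le0.06h_0$.

The functions $p_v$ give martingales between splits and are subadditive at splits. Hence their initial value satisfies $p_0\le\langle p_\rho\rangle$. On $\{\kappa_\rho\ge1/2\}$, either $h_\rho\ge\theta$ or $\rho=r_*$. In both cases $p_\rho\le h_\rho/\theta$. Thus
\[
p_0\le(1.03/\theta+0.06L)\,h_0 .
\]
This inequality also holds if $h_0\ge\theta$. Any state $(v,r,x)$ with $r<r_*$ can serve as the root, and $p_v=h_v$ at time $r_*$. Therefore $L\le1.03/\theta+0.06L$, which gives $L\le2/\theta$.
\end{proof}

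\subsection{Lemma \ref{l6} and its proof}

Recall that a cap of radius $\theta=\theta(s)$ has measure $e^{-s}$, and that $\lambda(s)=-ds/d\theta$.

\begin{lemma}\label{l6}
For large $d$ and all $s\ge1$, we have $\theta<\pi/2$ and
\[
d\cos^2\theta\ge c\min(s,d),\qquad d\cot\theta\le\lambda\le d\cot\theta+\tan\theta,\qquad0\le\frac{\lambda'(s)}{\lambda(s)}\le\frac Cs+\frac Cd .
\]
\end{lemma}

\begin{proof}
Since $e^{-s}<1/2$, we have $\theta<\pi/2$. A coordinate on $S^d$ has density comparable to $\sqrt d\,(1-x^2)^{(d-2)/2}$. Hence $e^{-s}\ge1/2-C\sqrt d\cos\theta$, so $d\cos^2\theta\ge c$. If $\cos\theta\le1/2$, integration over $[\cos\theta,\cos\theta+d^{-1/2}]$ gives $s\le C+Cd\cos^2\theta$. This proves the first bound.

Let $\omega\propto\sin^{d-1}\theta$ be the density of the angle, so that $\lambda=e^s\omega$. Integrating the identity $(\omega\tan\theta)'=(d+\tan^2\theta)\omega$ gives $d\le\lambda\tan\theta\le d+\tan^2\theta$. This is the second bound. Finally,
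\[
\lambda'(s)/\lambda(s)=1-(d-1)\cot\theta/\lambda ,
\]
which therefore lies between $1/d$ and $1/(d\cos^2\theta)$.
\end{proof}

\subsection{Lemma \ref{l7} and its proof}\label{secB7}

For $x,v\in S^d$, put $b=-\log\sigma_d(B(x,\angle(x,v)))$. For fixed $v$, the variable $b$ is standard exponential under $\sigma_d$, and $|\nabla_xb|=\lambda(b)$. Let $0\le\xi\le1$ be a fixed smooth function that vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Put $\epsilon=0.01$ and
\[
K_1(u)=1/\cosh(\epsilon u),\qquad K_2=K_1+K_1' .
\]
Both kernels are comparable to $e^{-\epsilon|u|}$ and satisfy $|K'|\le2\epsilon K$. Let $f\ge0$ be smooth with mass $z\le1$, and write $d\mu=f(v)\,d\sigma_d(v)$. For $K\in\{K_1,K_2\}$, define
\begin{gather*}
U_s(x)=\int\xi(b)e^bK(b-s)\,d\mu,\qquad J_s(x)=\lambda(s)\int\xi(b)e^bK(b-s)\frac{\nabla_xb}{\lambda(b)^2}\,d\mu,\\
q_s(x)=\int\xi'(b)e^bK(b-s)\,d\mu,\qquad w=(1+U)^{-3}.
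\end{gather*}
These are rotation-equivariant integral transforms of $f$ with integrable kernels, apart from $w$, and so all four are smooth. Outside the following proof, $K=K_1$.

\begin{lemma}\label{l7}
Let $d$ be large, $s_0\ge2$, and $s_1-s_0\le d\log d$. Then $\partial_sU=-\dv J/\lambda(s)+q$, and
\[
\int_{s_0}^{s_1}\!\!\int\big(w|J|^2+w|\nabla U|^2/\lambda(s)^2+|q|\big)\,d\sigma_d\,ds\le Cz .
\]
\end{lemma}

\begin{proof}
In polar coordinates, $\dv\{\varphi(b)\nabla b/\lambda(b)^2\}=\varphi'(b)-\varphi(b)$. For $\varphi(b)=\xi(b)e^bK(b-s)$, there is no flux at the pole because $e^{-b}\varphi(b)\to0$. This gives the stated identity. Also $|q_s|\le Cze^{-\epsilon s}$.

Differentiating $U$ in $x$ and $J$ in $s$ gives
\begin{equation}\label{tele}
\frac{\nabla U}{\lambda(s)}=\lambda(s)\int\xi e^b(K+K')(b-s)\frac{\nabla b}{\lambda(b)^2}\,d\mu+Z
=\Big(1+\frac{\lambda'}\lambda\Big)J-\partial_sJ+Z,
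\end{equation}
where
\[
|Z|\le C\int\xi e^bK(b-s)\,\delta(b,s)\,d\mu+Cze^{-\epsilon s},\qquad
\delta(b,s)=\Big|\frac{\lambda(b)}{\lambda(s)}-\frac{\lambda(s)}{\lambda(b)}\Big|.
\]
For $b,s\ge1$, Lemma \ref{l6} implies
\[
\delta(b,s)\le C(s^{-1}+d^{-1})(1+|b-s|)^Ce^{C|b-s|/d}.
\]
By Cauchy--Schwarz, the square of the integral in the bound for $Z$ is at most $U\int\xi e^bK\delta^2\,d\mu$. Similarly, $|J|^2\le U\int\xi e^bK(1+\delta)^2\,d\mu$. Since $wU\le1$ and $d$ is large,
\begin{equation}\label{err}
\int w|Z|^2d\sigma_d\le Cz(s^{-2}+d^{-2}),\qquad\int w|J|^2d\sigma_d\le Cz .
\end{equation}

Put $H(s)=\int\{\psi(U)-w|J|^2\}\,d\sigma_d$, so that $|H|\le Cz$. We have $\psi''(U)=-2w$. Also $|\partial_sU|\le2\epsilon U$, so $|\partial_sw|\le6\epsilon w$. Integration by parts and \eqref{tele} give
\begin{align*}
H'(s)&=\int\big\{-2wJ\cdot(\nabla U/\lambda+\partial_sJ)-(\partial_sw)|J|^2+\psi'(U)q\big\}\,d\sigma_d\\
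&\le\int\big\{-w|J|^2+2w|Z|^2+|q|\big\}\,d\sigma_d ,
\end{align*}
where we used $\lambda'\ge0$. Integrate over $[s_0,s_1]$ and apply \eqref{err}. For both kernels, we obtain $\iint w|J|^2\le Cz$.

Finally, the first equality in \eqref{tele} says that for $K=K_1$, the field $\nabla U/\lambda-Z$ is the field $J$ of the kernel $K_2$. The weights $w$ of the two kernels are comparable. Hence $\iint w|\nabla U|^2/\lambda^2\le Cz$, which completes the proof.
\end{proof}

\end{document}
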